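\documentclass[11pt,twoside]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\bas}{\mathcal{B}}
\newcommand{\sys}{\mathcal{S}}
\newcommand{\ep}{\varepsilon}
\newtheorem{teo}{\sc Theorem}
\newtheorem{defi}{\sc Definition}[section]
\newtheorem{lema}[defi]{\sc Lemma}
\newtheorem{prop}[defi]{\sc Proposition}
\newtheorem{thm}[defi]{\sc Theorem}
\newtheorem{obs}[defi]{\sc Remark}
\newenvironment{dem}{\noindent{\em Proof: }}{$\;\;\Box$\medskip}

\begin{document}

\title{Aperiodic Classes of $C^r$-Generic Diffeomorphisms That Are Not Adding Machines.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, on every closed manifold of dimension at least three and for every $2\le r\le\infty$, locally $C^r$-generic diffeomorphisms have aperiodic chain recurrence classes that are minimal and expansive but not uniquely ergodic. They also have aperiodic classes that are transitive but not minimal, and others that are not transitive. There are uncountably many classes of each kind. These behaviours were previously known only in the $C^1$ topology.
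\end{abstract}

\section{Introduction and statement of the main result.}

Let $M$ be a closed $C^\infty$ riemannian manifold of dimension $d\ge3$, and let $f\in\Diff^r(M)$. A $\delta$-pseudo-orbit of $f$ is a sequence $p_0,\dots,p_n$, with $n\ge1$, such that $\mathrm{dist}(f(p_i),p_{i+1})<\delta$ for $0\le i<n$. It is closed if $p_n=p_0$.

\begin{defi}\em
A point is chain recurrent if, for every $\delta>0$, it lies on a closed $\delta$-pseudo-orbit. Two such points are in the same {\em chain recurrence class} if, for every $\delta>0$, they lie on a common closed $\delta$-pseudo-orbit. A class is {\em aperiodic} if it contains no periodic point.
\end{defi}

We describe the dynamics on a class with the following notions.

\begin{defi}\em
A compact invariant set is {\em transitive} if it is the $\omega$-limit set of one of its points, and {\em minimal} if it is the $\omega$-limit set of each of them. It is {\em expansive} if, for some $\delta>0$, any two of its points are $\delta$-apart at some time. It is an {\em adding machine} if it is conjugate to an inverse limit of periodic orbits whose periods tend to infinity.
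\end{defi}

An adding machine is minimal and uniquely ergodic, and it is not expansive. Our result is that an aperiodic class of a generic smooth diffeomorphism need not have any of these three features.

\begin{teo}\label{main}
There is a non-empty open set $\mathcal U\subset\Diff^2(M)$ with the following property. For every $2\le r\le\infty$, each $f$ in a $C^r$-residual subset of $\mathcal U\cap\Diff^r(M)$ has uncountably many aperiodic classes of each of these types:
\begin{description}
\item{(A)} The class is minimal and conjugate to a subshift, hence expansive, and it is not uniquely ergodic.
\item{(B)} The class is transitive and not minimal.
\item{(C)} The class is the union of an adding machine and of one further orbit, asymptotic to it in both time directions. In particular it is uniquely ergodic and not transitive.
\end{description}
\end{teo}

The proof occupies Sections \ref{sec2} to \ref{sec7}.

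\medskip

Bonatti and D\'{\i}az (\cite{BD}) showed that locally $C^1$-generic diffeomorphisms have aperiodic classes. Their examples are adding machines, and the problem of finding what other dynamics these classes can carry is discussed in \cite{C}. In the $C^1$ topology it was answered by Bonatti and Shinohara (\cite{BS2}), whose work is the closest to ours. In dimension three they obtained aperiodic classes that are minimal and expansive, minimal and not uniquely ergodic, transitive and not minimal, and uniquely ergodic and not transitive. Their perturbations rely on flexible periodic points (\cite{BS1}), and are small only in the $C^1$ topology.

For $r\ge2$, aperiodic classes appear in Newhouse domains as intersections of nested periodic discs (see \cite{BDV}, Chapter 3). A shrinking sequence of periodic discs can only produce an adding machine, however rich the return maps to the discs are. To our knowledge, no other kind of aperiodic class was known for $C^r$-generic diffeomorphisms with $r\geq 2$. Theorem \ref{main} gives the four behaviours of \cite{BS2} in all these topologies, including $C^\infty$.

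\medskip

The general scheme is that of self-replicating classes, as in \cite{BD}, \cite{BCDG} and \cite{BS2}. We consider a box that returns to itself along two branches, and such that the orbits which leave the branches never come back. We show that a small perturbation creates inside it a much thinner box of the same kind, whose branches follow two long words in the old ones. Iterating, we obtain a class that is described by a sequence of substitutions.

The difficulty is to make the thin box return along two {\em different} routes while keeping it isolated. For this we need a strong unstable disc with exactly two surviving points, which we call a fork. The Gap Lemma makes forks persistent (Lemma \ref{fork}), as Newhouse's theorem does for homoclinic tangencies. Combining both, we replace the two points by two arcs of stable manifold contained in an unstable manifold (Proposition \ref{flat}). Along such arcs we can prescribe the two return maps (Proposition \ref{rescale}).

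The creation of tangencies of high order, and the rescaling to one-dimensional maps near them, are ideas of Gonchenko, Turaev and Shilnikov (\cite{GTS}). Mints and Turaev extended them to higher dimensions (\cite{MT}), and arcs of tangency were used by Kaloshin (\cite{K}). We prove the versions that we use, because we must control the itineraries of all the orbits involved.

\medskip

We end with an open question. Our classes are generated by two words at each scale, so they have zero entropy. Can an aperiodic class of a $C^r$-generic diffeomorphism, $r\ge2$, have positive entropy?

\section{Traps and systems of two branches.}\label{sec2}

\begin{defi}\em
A compact set $K\subset M$ is a {\em trap} if each of its points has a positive iterate in the interior of $K$. Its basin $\bas(K)$ is the set of all the points of $M$ that have such an iterate.
\end{defi}

The basin is open, invariant, and contains $K$. By compactness, after a small perturbation of $f$ the set $K$ is still a trap, and a given compact subset of $\bas(K)$ is still in its basin.

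\begin{lema}\label{trap}
If a chain recurrence class meets $\bas(K)$, then each of its orbits visits $K$ with bounded gaps, in the past and in the future.
\end{lema}

\begin{dem}
By compactness there are $n$ and $\delta_0$ such that any $\delta_0$-pseudo-orbit starting in $K$ is again in $K$ within $n$ steps. The class contains a point $p\in K$. Let $q$ be any point of the class. For $\delta<\delta_0$, a closed $\delta$-pseudo-orbit through $p$ and $q$, repeated periodically, meets $K$ within $n$ steps after $q$. Letting $\delta\to0$, one of $q,f(q),\dots,f^n(q)$ is in $K$. The class is invariant, so this applies to all the iterates of $q$.
\end{dem}

\begin{obs}\label{model} The one-dimensional model. \em
Put $I=[-4,14]$, $J=[-3,-1]$, $H=[0,10]$, and
$$I_1=[0,4],\quad I_2=[6,10],\quad I_3=[4.9,5.1],\quad G=[5.4,5.6],\quad c=4.5.$$
Put $\eta=1/100$ and $y_P=50/7$. In the list below, ``near'' a set means in its $2\eta$-neighborhood. We fix $C^\infty$ maps $h_a,h_b\colon I\to\mathrm{int}\,I$ such that:
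\begin{description}
\item{(M1)} $h_a(y)=\frac52y$ near $I_1$, and $h_a(y)=\frac52(10-y)$ near $I_2$. So $h_a(y_P)=y_P$.
\item{(M2)} $h_a(y)=y_P-(y-c)^2$ near $c$.
\item{(M3)} $h_b(y)=50(y-4.9)$ near $I_3$.
\item{(M4)} $h_a(y)=65(y-5.4)-1$ and $h_b(y)=h_a(y)-1$ on $G$.
\item{(M5)} $h_b=-2$ near $J\cup I_1\cup I_2\cup\{c\}$, and $h_a=-2$ near $J\cup I_3$.
\end{description}
The intervals $G\cap h_a^{-1}(H)$ and $G\cap h_b^{-1}(H)$ lie in the interior of $G$. They overlap, and neither contains the other.

We denote by $I_i^+$ the open $\eta$-neighborhood of $I_i$, and put
$$H^+=[-\eta,10+\eta],\qquad O_a=I_1^+\cup I_2^+\cup(c-\eta,c+\eta),\qquad O_b=I_3^+.$$
\end{obs}

Let $\XX=[-1,1]^{d-2}$ and $\BB=\XX\times I\times[-1,1]$, with coordinates $(x,y,z)$. A point lies {\em over} a subset of $I$ if its coordinate $y$ belongs to that subset. The letter $s$ always ranges over $\{a,b\}$.

\begin{defi}\label{system}\em
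An {\em $\ep$-system} $\sys$ for $f\in\Diff^2(M)$ consists of:
a box $B\subset M$, identified with $\BB$ by a smooth chart defined on a neighborhood of it; a trap $E$; two disjoint compact sets $B_a,B_b\subset B$, called branches; and two positive integers $\tau_a,\tau_b$ with $\tau_b\ge\tau_a/3$. The maps $F_s=f^{\tau_s}|_{B_s}$ must satisfy:
\begin{description}
\item{(S1)} $F_s(B_s)\subset B$. Writing $F_s(x,y,z)=(x',y',z')$, the variables $(x',y,z)$ identify $B_s$ diffeomorphically with $\BB$. The map $(x',y,z)\mapsto(x,y',z')$ takes values in $\mathrm{int}\,\BB$, and its $C^2$ distance to $(x_s,h_s(y),0)$ is less than $\ep$ for some constant $x_s$.
\item{(S2)} The {\em levels} $f^j(B_s)$, $0\le j<\tau_s$, are disjoint from $E$. Those with $j>0$ are disjoint from $B$.
\item{(S3)} $B\setminus(B_a\cup B_b)\subset\bas(E)$.
\end{description}
\end{defi}

We write $F$ for the map equal to $F_s$ on $B_s$. A point {\em follows} a word $s_0\cdots s_{n-1}$ if its $i$-th iterate by $F$ is in $B_{s_i}$ for $0\le i<n$. The number $\ep$ is always small, and the constants in $O(\ep)$ depend only on the model and on $d$.

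The points of $B$ with $x\in\partial\XX$ are outside the branches. So the points of $B_s$ with $x'\in\partial\XX$ are in $\bas(E)$, and the {\em closure} of the set in (S3) is contained in $\bas(E)$. This has two consequences. First, $E\cup B$ is a trap. Second, by the implicit function theorem, an $\ep$-system persists under $C^2$-small perturbations of $f$, with the same $B$, $E$ and $\tau_s$.

\begin{defi}\em
A {\em strong disc} is the graph of a $C^1$ map $\XX\to I\times[-1,1]$ whose derivative has norm at most $\sqrt\ep$. An orbit segment of $F$ is {\em clean} if each of its points in $B_s$ lies over $O_s$. We put $E^+=E\cup\{p\in B: p\mbox{ lies over }J\}$.
\end{defi}

\begin{lema}\label{discs}
Let $D$ be a strong disc.
\begin{description}
\item{(i)} $F_s$ maps $D\cap B_s$ diffeomorphically onto a strong disc, and expands its tangent vectors by a large factor.
\item{(ii)} $E^+$ is a trap.
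\item{(iii)} If some point of $D$ lies over $O_s$, then $D\setminus B_s\subset\bas(E^+)$.
\end{description}
\end{lema}

\begin{dem}
Let $D$ be the graph of $p(x)$, and write $x=\chi(x',y,z)$ in (S1). For each $x'\in\XX$, the equation $x=\chi(x',p(x))$ has a unique solution, by contraction, and $\partial x/\partial x'=O(\ep)$. So the image is a graph over $\XX$ with derivative $O(\ep)$. This proves (i).

By (M5), both branches send the points over $J$ to points over $\mathrm{int}\,J$. Together with (S3) this gives (ii).

The coordinate $y$ varies on $D$ by $O(\sqrt\ep)<\eta$. So in (iii), again by (M5), the branch other than $B_s$ sends its part of $D$ to points over $J$. The points of $D$ outside both branches are in $\bas(E)$.
\end{dem}

By (S2) the levels are pairwise disjoint. Let $\Lambda$ be the compact set of the points whose whole $f$-orbit stays in their union. Let $\Omega$ be the space of pairs $(\omega,j)$ with $\omega\in\{a,b\}^{\mathbb Z}$ and $0\le j<\tau_{\omega_0}$. On $\Omega$ we consider the map that increases $j$ by one, and shifts $\omega$ and resets $j$ when $j$ reaches $\tau_{\omega_0}$. The itinerary is a continuous equivariant map $\pi\colon\Lambda\to\Omega$.

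The {\em cells} of $\sys$ are the sets $f^j(B_s\cap F_s^{-1}(B_{s'}))$, with $s,s'\in\{a,b\}$ and $0\le j<\tau_s$. Its {\em mesh} is the largest diameter of a cell.

\begin{lema}\label{coding}
The map $\pi$ is onto. If the mesh is less than $\delta$, any two points of $\Lambda$ are joined by a $\delta$-pseudo-orbit in $\Lambda$. A chain recurrence class that meets $\Lambda$ is contained in $\Lambda$.
\end{lema}

\begin{dem}
By Lemma \ref{discs}(i) every finite word is followed by some point, so $\pi$ is onto by compactness. Hence some orbit in $\Lambda$ goes from any given cell to any other, which gives the second assertion.

A class that meets $\Lambda$ meets $\bas(E\cup B)$. It does not meet $\bas(E)$, by Lemma \ref{trap} and (S2). By Lemma \ref{trap} again, its orbits visit $B$ with bounded gaps. By (S3) each visit is to a branch.
\end{dem}

\begin{defi}\em
A system $\sys'$ is a {\em descendant} of $\sys$, with words $a',b'$, if $B'\subset B$, the points of $B'_s$ follow the word $s'$ in $\sys$, and $F'_s$ is the corresponding iterate of $F$.
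\end{defi}

In this case $\Lambda'\subset\Lambda$. The substitution $a\mapsto a'$, $b\mapsto b'$ defines a map $\Omega'\to\Omega$ that sends $\pi'(p)$ to $\pi(p)$.

\section{Persistence of tangencies and of forks.}\label{sec3}

Let $\sys$ be an $\ep$-system. From now on, invariant manifolds and homoclinic orbits are those of $F$.

\begin{obs}\label{saddles} The saddles and the center surface. \em
By (M1) and (M3), the orbits that use $F_a$ over $I_1^+\cup I_2^+$ and $F_b$ over $I_3^+$ form a horseshoe on three symbols, with one-dimensional stable manifolds. All its orbits are clean. Let $P$ and $Q$ be its fixed points over $I_2^+$ and $I_3^+$. The horseshoe contains transverse orbits of the following kinds:
\begin{itemize}
\item infinitely many homoclinic orbits of $P$ with itinerary $a^\infty$;
\item homoclinic orbits of $P$ with itinerary $a^\infty b^ia^\infty$, for each $i\ge1$;
\item heteroclinic orbits from $P$ to $Q$ and from $Q$ to $P$, with itineraries $a^\infty b^\infty$ and $b^\infty a^\infty$.
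\end{itemize}
The multipliers of $P$ are $\sigma=-5/2+O(\ep)$, $\lambda=O(\ep)$, and $d-2$ others whose inverses are $O(\ep)$. The same holds for $Q$, with $50$ in place of $-5/2$.

The points that follow $a^\infty$ in the future form a surface $S$, the graph of a function $x=\Xi(y,z)$. It meets each strong disc once. The graph transform that defines $S$ contracts at rate $O(\ep)$, while the derivatives along $S$ are bounded independently of $\ep$. By the theory of normal hyperbolicity (\cite{HPS}):
\begin{itemize}
\item $\Xi-x_a=O(\ep)$ in $C^2$, and $\Xi$ depends continuously on $f$ in the $C^2$ topology;
\item for each $k$, the function $\Xi$ is $C^k$ if $f$ is $C^\infty$ and $\ep$ is small enough in terms of $k$.
\end{itemize}
In the coordinates $(y,z)$, the map $g=F_a|_S$ embeds the rectangle $I\times[-1,1]$ in its interior. It is $O(\ep)$-close in $C^2$ to $(h_a(y),0)$.
\end{obs}

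We use Newhouse's theorem in the following local form.

\begin{thm}\label{newhouse} {\em\bf (Newhouse)}
Let $g$ be a $C^k$ surface diffeomorphism, $3\le k<\infty$, with a saddle fixed point $P$ such that $|\det Dg(P)|<1$. Assume that $P$ has an orbit of quadratic homoclinic tangency, and let $W$ be an open neighborhood of the closure of this orbit. Then arbitrarily $C^k$-close to $g$ there is $g_0$ with this property:

$(*)$ Every map $C^2$-close to $g_0$ has a basic set $\Gamma\subset W$ containing the continuation of $P$, and an orbit in $W\setminus\Gamma$ along which an unstable leaf and a stable leaf of $\Gamma$ have a quadratic tangency.
\end{thm}

See \cite{N}, Theorem 1, and \cite{PT}, Chapter 6. The construction given there takes place in an arbitrarily small neighborhood of the closure of the orbit of tangency. So it applies to the embeddings of Remark \ref{saddles}.

\begin{defi}\em
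The system $\sys$ is {\em wild} if its map $g$ has property $(*)$, with $W=\{y\in O_a\}$.
\end{defi}

This condition is $C^2$-open in $f$. To obtain it, let $h_{a,t}=h_a+t\beta$, where $\beta$ is a bump function supported in $(c-\eta,c+\eta)$ and equal to $1$ around $c$. Put $h_{b,t}=h_b$.

\begin{lema}\label{getwild}
Given $k\ge3$ and $\ep'>0$, there are $t_0>0$ and $\ep''>0$ with the following property. Let $f_t$, $|t|\le t_0$, be a continuous family of $C^\infty$ diffeomorphisms. Assume that it has a continuous family of systems satisfying Definition \ref{system} with $\ep''$ and $h_{s,t}$ in place of $\ep$ and $h_s$. Then some $f_t$ is a $C^k$ limit of $C^\infty$ diffeomorphisms for which the continuation of its system is a wild $\ep'$-system.
\end{lema}

\begin{dem}
Take $\ep''\ll t_0$ so small that all these systems are $\ep'$-systems whose surface $S$ is $C^{k+1}$.

In $S$, the unstable curve of $P$ contains a graph over $H^+$ whose past stays over $I_2^+$. This graph is $O(\ep'')$-close in $C^2$ to $z=0$. The local stable curve of $P$ is $O(\ep'')$-close in $C^2$ to $y=y_P$. Apply $g$ to the part of the graph around $y=c$. By (M2), the displacement of the image from the stable curve, in the direction of $y$, is $t-(y-c)^2+O(\ep'')$ in $C^2$. Its maximum has opposite signs at $t=\pm t_0$. So for some $t$ there is a quadratic homoclinic tangency, and its orbit lies over $O_a$.

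Theorem \ref{newhouse} gives $g_0=\theta\circ g$, where $\theta$ is $C^k$-close to the identity and can be taken supported in the interior of the rectangle. Near $S$ define
$$\Theta(x,p)=\big(x-\Xi(p)+\Xi(\theta(p)),\ \theta(p)\big),\qquad p=(y,z),$$
and interpolate with the identity so that $\Theta$ is supported in $\mathrm{int}\,B$. Then $\Theta\circ f_t$ is $C^k$-close to $f_t$, has the same surface $S$, and induces $g_0$ on it. Finally approximate it by a $C^\infty$ diffeomorphism.
\end{dem}

We now turn to forks. Let $\Sigma\subset W^u(P)$ be the set of the points over $H^+$ whose past follows the letter $a$ and stays over $I_2^+$. It is a hypersurface, the graph over $\XX\times H^+$ of a function that is $O(\ep)$ in $C^2$. In the coordinates $(x,y)$, the map $F^{-1}\colon\Sigma\to\Sigma$ is $O(\ep)$-close in $C^2$ to
$$(x,y)\mapsto\big(x_a,\ y_P-\tfrac25(y-y_P)\big).$$
Let $l=dy+O(\ep)$ be a left eigenvector of its derivative at $P$, for the eigenvalue $1/\sigma$. Define
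$$Y=\lim_{n\to\infty}\sigma^n\,l\big(F^{-n}(\cdot)-P\big).$$
The map $F^{-1}$ has Lipschitz constant less than $1/2$, so consecutive terms differ by $O(\ep|\sigma|^n4^{-n})$ in $C^1$. Therefore
\begin{equation}\label{koenigs}
Y\circ F^{-1}=Y/\sigma,\qquad Y=y-y_P+O(\ep)\ \mbox{ in }C^1 .
\end{equation}
The level sets of $Y$ are the strong unstable leaves in $\Sigma$. Away from the ends of $H^+$ they are strong discs, of slope $O(\ep)$. We put $D_P=\{Y=0\}$.

\begin{lema}\label{fork}
There are points $p_s\in\Sigma\cap B_s$, lying over $\mathrm{int}\,G$, such that $Y(p_a)=Y(p_b)$. Each $p_s$ is a limit of transverse homoclinic points $p'_s\in\Sigma\cap B_s$ of $P$ such that the future of $F(p'_s)$ is clean and follows $a^\infty$.
\end{lema}

\begin{dem}
Let $K$ be the set of the points of $S$ whose forward orbit stays over $I_1^+\cup I_2^+$. Call a curve in $S$ horizontal if it is the graph of a function $z(y)$ of $C^2$ norm at most $1$, on an interval containing $H^+$. The two parts of such a curve over $I_1^+$ and $I_2^+$ are sent by $g$ to horizontal curves. In the coordinate $y$, these two maps are $O(\ep)$-close in $C^2$ to the affine maps of (M1).

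So $K$ meets a horizontal curve in a Cantor set whose convex hull is $O(\ep)$-close to $H$. The distortion of all the compositions of these maps is $1+O(\ep)$. Hence each interval of the binary construction of this set splits into an interval, a gap and an interval whose lengths are in the ratios $2:1:2$, up to $O(\ep)$. Its thickness is at least $2-O(\ep)$.

The part of $\Sigma\cap F_s^{-1}(S)$ over $G$ is a curve, which $F_s$ sends to a horizontal curve. By (M4) and (\ref{koenigs}), the function $Y\circ F_s^{-1}$ on the latter is $C^1$-close to an affine function of $y$. It sends the points of $K$ to a Cantor set $K_s\subset\mathbb R$ of thickness larger than $1$. The convex hull of $K_s$ is close to the translate of $G\cap h_s^{-1}(H)$ by $-y_P$.

The two hulls overlap and neither contains the other, so neither set lies in a gap of the other. By the Gap Lemma (\cite{PT}, Chapter 4), $K_a\cap K_b\ne\emptyset$. This gives $p_a$ and $p_b$.

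On a horizontal curve, the points of $K$ whose orbits end up over $I_2^+$ are dense among the points of $K$. They belong to $W^s(P)$, which is almost vertical there. This gives the points $p'_s$.
\end{dem}

Theorem \ref{main} will follow by iterating the next statement, which is proved in Section \ref{sec6}. The symbol $a^*$ stands for a power $a^n$ with $n\ge2$, not necessarily the same at each occurrence.

\begin{thm}\label{replicate}
For every integer $\ell\ge4$ there is $\ep(\ell)>0$ with the following property. Let $f$ be $C^\infty$, with a wild $\ep(\ell)$-system $\sys$. Let $k\ge3$, $\ep'>0$, $\delta>0$, and let $V$ be an open neighborhood of $P$.

Then arbitrarily $C^k$-close to $f$ there is a $C^\infty$ diffeomorphism for which $\sys$ has a descendant $\sys'$ that is a wild $\ep'$-system of mesh less than $\delta$. No level of $\sys'$ contains $P$, and each of its two branches has a level contained in $V$. Its words can be taken of any of the following forms:
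\begin{description}
\item{(A)} $a'=a^*b^2a^*$ and $b'=a^*b\,a^*b^ja^*$, with $j\ge3$. Moreover, the letters $b$ take up less than $4/\ell$ of the time $\tau'_a$, and the letters $a$ take up less than $4/\ell$ of the time $\tau'_b$.
\item{(B)} $a'=a^*$ and $b'=a^*b\,a^*b\,a^*$.
\item{(C)} $a'=a^*$ and $b'=a^*b\,a^*$.
\end{description}
\end{thm}

\section{Tangencies of high order and flat forks.}\label{sec4}

In this section $f$ is $C^\infty$, it has a wild $\ep$-system, and $k\ge3$ is fixed. A small perturbation means a $C^\infty$ diffeomorphism arbitrarily $C^k$-close to $f$. The system remains a wild $\ep$-system after such a perturbation.

\begin{obs} Form of the perturbations. \em
We replace $f$ by $\Theta\circ f$, with $\Theta$ supported in $\mathrm{int}\,B$. By (S2) this replaces $F$ by $\Theta\circ F$. Suppose that a piece of unstable manifold and a piece of stable manifold cross the support, and that the past of the first and the future of the second avoid it. Then the first piece is moved by $\Theta$ and the second is unchanged. Equivalently, as seen from the past, the second is moved by $\Theta^{-1}$.
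\end{obs}

\begin{obs}\label{linear} Linear coordinates. \em
After a first small perturbation, the multipliers of $P$, and those of $Q$, have no resonances, and $\log|\lambda|/\log|\sigma|$ is irrational. By Sternberg's theorem (\cite{S}), there are $C^\infty$ coordinates near $P$ in which
$$F(X,Y,Z)=(AX,\sigma Y,\lambda Z),\qquad X\in\mathbb R^{d-2}.$$
We normalize them so that $Y$ agrees with (\ref{koenigs}) on $\{Z=0\}$. There are similar coordinates near $Q$. All later perturbations are supported away from $P$ and $Q$, so these coordinates remain linearizing in smaller neighborhoods.

In small enough neighborhoods of $P$ and $Q$, the sets where $Y$ and $Z$ are constant are pieces of strong discs. Also, every strong disc is transverse there to $\{X=0\}$, since this surface is almost tangent at the fixed point to $\{x=\mbox{constant}\}$.
\end{obs}

In this section, a {\em tangency} is a clean non-transverse homoclinic orbit $\zeta$ of $P$ with itinerary $a^\infty$. It has {\em order at least $m$} if a defining function of the unstable hypersurface vanishes to order at least $m$ along the stable curve. Choose points $\zeta^-=(X_0,Y_0,0)$ and $\zeta^+=(0,0,Z_0)$ of $\zeta$ close to $P$.

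By Lemma \ref{discs}(i), a stable curve is never tangent to a strong disc. So at $\zeta^-$ the stable curve has the form $Y\mapsto(X(Y),Y,\Pi(Y))$. At $\zeta^+$ the unstable hypersurface is tangent to the $Z$-axis and to a strong disc, so it is a graph $Y=\varphi(X,Z)$. The order is that of the zero of $\Pi$ at $Y_0$, and also that of the zero of $\varphi(0,\cdot)$ at $Z_0$.

\begin{lema}\label{many}
For every $n_0$, a small perturbation has $n_0$ distinct quadratic tangencies.
\end{lema}

\begin{dem}
We first create one. The set $\Gamma$ of $(*)$ is hyperbolic for $F$. Its stable leaves lie in $S$, and its unstable leaves are hypersurfaces transverse to $S$. So $(*)$ gives a point where a stable leaf and an unstable leaf have quadratic contact. Take a ball around it that is disjoint from $\Gamma$ and from the rest of its orbit.

The invariant manifolds of $P$ are dense in the leaves of $\Gamma$. They contain pieces $C^2$-close to these two leaves, whose future and past, respectively, are clean and avoid the ball. A small translation supported in the ball makes them tangent.

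Now let $\zeta$ be one of finitely many quadratic tangencies. We create one more without destroying them. Take two different transverse homoclinic orbits of the horseshoe, with itinerary $a^\infty$. Let $(0,0,Z_*)$ be a point of the first and $(X_*,Y_*,0)$ a point of the second. We have $Z_*\ne0$. Also $Y_*\ne0$, because $D_P$ meets $S$ only at $P$.

The $n$-th image of the unstable hypersurface through $(0,0,Z_*)$ passes near $\zeta^-$, as a graph $Z=\lambda^n(Z_*+o(1))$. Move the stable curve through $(X_*,Y_*,0)$ by $t$ in the direction of $Y$. We do it in a ball that avoids the rest of its orbit, the first transverse orbit and the given tangencies. The $m$-th preimage of this curve passes near $\zeta^+$, as a graph over $Z$ with
$$X=o(|\sigma|^{-m}),\qquad Y=\sigma^{-m}(Y_*+t+o(1)).$$
All these estimates hold in $C^2$.

Let $T$ be the iterate of $F$ that sends $\zeta^-$ to $\zeta^+$. The restriction of $Z\circ T^{-1}$ to the $Z$-axis has a non-degenerate critical point at $\zeta^+$, with value $0$. Moreover $c_0=\partial_Y(Z\circ T^{-1})(\zeta^+)\ne0$. Since $\sigma<0$ and $\log|\lambda|/\log|\sigma|$ is irrational, we can let $m,n\to\infty$ with $\sigma^m\lambda^n\to c_0Y_*/Z_*$.

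Pull the curve back by $T$, and consider its height above the hypersurface. This function has a non-degenerate critical point, with critical value
$$c_0\sigma^{-m}(Y_*+t)-\lambda^nZ_*+o(|\sigma|^{-m})=c_0\sigma^{-m}(t+o(1)).$$
It vanishes for some $t=o(1)$, which gives a new quadratic tangency. Its orbit stays close to three clean orbits with itinerary $a^\infty$, so it has these two properties as well.
\end{dem}

\begin{lema}\label{order}
Let $\zeta_1$ be a tangency of order at least $m\ge2$, and let $\zeta_2$ be a different, quadratic tangency. Then a small perturbation, supported in arbitrarily small balls around $\zeta_1^+$ and $\zeta_2^-$, has a tangency of order at least $m+1$.
\end{lema}

\begin{dem}
Let $Y=\varphi(X,Z)$ be the unstable hypersurface at $\zeta_1^+=(0,0,Z_1)$. We may assume that $e=\partial_Z^m\varphi(0,Z_1)\ne0$. Let $(X(Y),Y,\Pi(Y))$ be the stable curve at $\zeta_2^-$, whose $Y$-coordinate we call $Y_2$.

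For small $\delta\ne0$ and large $n$, move this curve in the direction of $Z$ by $\lambda^nZ_1-\Pi(Y_2+\delta)$. Its $n$-th preimage contains the arc
$$Z\mapsto\big(A^{-n}X(Y_n(Z)),\ \sigma^{-n}Y_n(Z),\ Z\big),\qquad Y_n(Z)=\Pi^{-1}\big(\Pi(Y_2+\delta)+\lambda^n(Z-Z_1)\big),$$
defined for $Z$ close to $Z_1$. Here $\Pi^{-1}$ is the local inverse at $Y_2+\delta$. By the Morse Lemma, $\Pi^{-1}$ is a local diffeomorphism composed with a square root. Hence, as $\delta\to0$,
$$Y_n^{(j)}(Z_1)=(c_j+o(1))\,\delta\,\kappa^j\quad(j\ge1),\qquad\kappa=\lambda^n/\delta^2,$$
with constants $c_j\ne0$.

Choose $\delta=\delta_n$ so that $c_m\delta\kappa^m=e\,\sigma^n$. This is possible because $\delta$ appears with the odd exponent $1-2m$. Then $\delta_n\to0$, and consequently $|\kappa|\to\infty$. So the derivatives of $\sigma^{-n}Y_n$ at $Z_1$ of orders $0,\dots,m-1$ tend to $0$, and that of order $m$ tends to $e$.

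The derivatives of $X\circ Y_n$ at $Z_1$, up to order $m$, are $O(|\sigma|^n)$, and $\|A^{-n}\|\,|\sigma|^n\to0$. Therefore the Taylor polynomial of degree $m$ at $Z_1$ of
$$Z\mapsto\sigma^{-n}Y_n(Z)-\varphi\big(A^{-n}X(Y_n(Z)),Z\big)$$
tends to $0$. Add this polynomial to the coordinate $Y$ near $\zeta_1^+$, using a fixed bump function. The moved hypersurface has contact of order at least $m+1$ with the arc. Both perturbations tend to the identity in $C^\infty$. The new orbit stays close to $\zeta_1\cup\zeta_2\cup\{P\}$, and crosses each support once.
\end{dem}

\begin{prop}\label{flat}
Let $R_a,R_b\in\{P,Q\}$. After a small perturbation there are arcs $\gamma_s\subset\Sigma\cap B_s$, lying over $\mathrm{int}\,G$, such that:
\begin{description}
\item{(i)} $Y$ maps $\gamma_a$ and $\gamma_b$ diffeomorphically onto the same interval.
\item{(ii)} $\gamma_s\subset W^s(R_s)$, and the future of $F(\gamma_s)$ is clean. It follows $a^\infty$ if $R_s=P$, and $a^*b^\infty$ if $R_s=Q$.
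\end{description}
\end{prop}

\begin{dem}
Create $2k$ quadratic tangencies with Lemma \ref{many}. By Lemma \ref{order}, they yield two different tangencies of order at least $k+1$.

For each of the two, add $\beta_\rho\Pi(Y)$ to the coordinate $Z$, where $\beta_\rho$ is a bump function of radius $\rho$ around $\zeta^-$. This perturbation has $C^k$ size $O(\rho)$, and it puts an arc of the stable curve inside the unstable hypersurface. Pulling back, we obtain two arcs $\alpha_a,\alpha_b\subset W^s(P)\cap\{Z=0\}$. They are graphs over $Y$, and their orbits are clean and follow $a^\infty$.

Apply Lemma \ref{fork} to the present map. Fix a vector field that is tangent to $\Sigma$, increases $Y$ at $p_b$, and is supported in a small ball over $G$ that does not contain $p_a$. Then choose $p'_a$ and $p'_b$ very close to $p_a$ and $p_b$.

Take a small ball around a point of each $\alpha_s$. We can choose these balls to avoid:
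\begin{itemize}
\item the rest of the orbits of their two centers;
\item the orbits of $p'_a$ and $p'_b$, and a heteroclinic orbit of the horseshoe from $P$ to $Q$;
\item the past of the part of $\Sigma$ over $G$.
\end{itemize}
The second requirement is possible because those orbits are transverse, and the third because a clean orbit never lies over $G$. By the third, perturbations in the balls change neither $\Sigma$ nor $Y$ over $G$.

By the Inclination Lemma, the iterates of a small piece of $\Sigma$ at $p'_s$ cross the ball of $\alpha_s$ as graphs $Z=\varphi_n(X,Y)$, with $\varphi_n\to0$ in $C^k$. If $R_s=Q$, the same lemma, applied to the heteroclinic orbit, gives arcs $(X_n(Y),Y,Z_n(Y))$ of $W^s(Q)$ that converge to $\alpha_s$ in $C^k$. If $R_s=P$, let all these arcs be $\alpha_s$.

Add $Z_n(Y)-\varphi_n(X_n(Y),Y)$ to the coordinate $Z$, using a fixed bump function in the ball. For large $n$ this is a small perturbation, and it puts the middle part of the arc inside the hypersurface. The preimage of that part is an arc $\gamma_s\subset\Sigma$, close to $p'_s$, that satisfies (ii). As it is a stable curve, it is not tangent to the level sets of $Y$.

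The values of $Y$ on $\gamma_a$ and on $\gamma_b$ are as close as we wish. Let $\Theta_t$ be the flow of the vector field fixed above. Replacing $f$ by $\Theta_t\circ f$ keeps the two arcs in $\Sigma$ and in their stable manifolds, and changes $Y$ near $p_b$ into $Y\circ\Theta_t^{-1}$. For a suitable small $t$ the two ranges of $Y$ overlap. Shrinking the arcs, we get (i).
\end{dem}

\section{Approximation to the one-dimensional model.}\label{sec5}

Let $f$ satisfy the conclusion of Proposition \ref{flat}. We build a new box whose two return maps follow $\gamma_a$ and $\gamma_b$.

Using $F$, extend the coordinates $(X,Y,Z)$ from a neighborhood of $P$ to a neighborhood of $D_P$. For small $\delta_1$, the functions $(x,Y,Z)$ are coordinates on
$$\mathcal N=\{x\in\XX,\ |Y|\le\delta_1,\ |Z|\le\delta_1\}.$$
This set lies over $O_a$, and the subsets where $Y$ and $Z$ are constant are strong discs. A point of $\mathcal N$ with $|Z|\le|\lambda|\delta_1$ has its preimage in $\mathcal N\cap B_a$, given by the linear formula.

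Fix $m$ large, and interior points $q_s$ of the arcs $F^{-m}(\gamma_s)\subset\mathcal N\cap\{Z=0\}$ with the same coordinate $Y=y_0$. Then $y_0\ne0$. Fix also, for each $s$, a transverse orbit of the horseshoe from $R_s$ to $P$, which we call the {\em connecting orbit}. Let $(A_s,\sigma_s,\lambda_s)$ be the linear part at $R_s$.

\begin{obs} The two transitions. \em
Let $T_s$ be an iterate of $F$ that sends $q_s$ to the local stable curve of $R_s$. Let $L_s$ be an iterate of $F$ that sends a point of the connecting orbit in the local unstable manifold of $R_s$ to the local stable curve of $P$. We take the end point of $T_s$ and the two end points of $L_s$ close to the saddles.

By Lemma \ref{discs}(i) and Remark \ref{linear}, each transition can be written using as independent variables the initial $Y$ and $Z$ and the final $X$. Omitting the index $s$ from the functions, we write
$$T_s\colon(x,Y,Z)\mapsto(X_1,Y_1,Z_1),\qquad(x,Y_1,Z_1)=(\chi,\phi,\psi)(Y,Z,X_1),$$
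$$L_s\colon(X_2,Y_2,Z_2)\mapsto(X_3,Y_3,Z_3),\qquad(X_2,Y_3,Z_3)=(\chi^*,\phi^*,\psi^*)(Y_2,Z_2,X_3),$$
near $(y_0,0,0)$ and $(y_*,0,0)$ respectively, where $y_*$ corresponds to the connecting orbit.

The arc through $q_s$ lies in $\{Z=0\}$, and $T_s$ sends it into the $Z$-axis. Therefore
\begin{equation}\label{vanish}
\phi(Y,0,0)\equiv0,
\end{equation}
and $\psi_0(Y)=\psi(Y,0,0)$ is a local diffeomorphism. For $L_s$ we have $\phi^*(y_*,0,0)=0$. By transversality, $\nu=\partial_{Y_2}\phi^*(y_*,0,0)\ne0$.
\end{obs}

Let $\rho$ be small and $N$ large. Put $N_s=N$ if $R_s=P$, and $N_s=\ell N$ if $R_s=Q$. The new box $B'\subset\mathcal N$ is defined by the chart
$$Y=y_0+\rho\,\hat y,\qquad Z=\ep^{N/2}\hat z,\qquad(x,\hat y,\hat z)\in\BB .$$
Extend the maps $h_{s,t}$ of Lemma \ref{getwild} smoothly to $\mathbb R$, and put $\tilde h(Y)=y_0+\rho\,h_{s,t}((Y-y_0)/\rho)$. Near $T_s(q_s)$ we add to the coordinate $Y_1$ the function
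\begin{equation}\label{insert}
\sigma_s^{-N_s}\Big(y_*+\nu^{-1}\sigma^{-N}\,\tilde h\big(\psi_0^{-1}(Z_1)\big)\Big),
\end{equation}
using a bump function that does not depend on $\rho$, $N$ or $t$. This defines diffeomorphisms $f_t$. For fixed $\rho$ they tend to $f$ in $C^\infty$ as $N\to\infty$, uniformly for $|t|\le t_0$.

The orbits of $q_a$ and $q_b$ lie over $G$ exactly once, with different letters, and the connecting orbits never do. So we can choose the two supports to avoid the connecting orbits, the set $\mathcal N\cap\{Z=0\}$, and all the other points of the orbits of $q_a$ and $q_b$.

Let $s'$ be the word of the following route: the transition $T_s$, then $N_s$ steps near $R_s$, then $L_s$, then $N$ steps near $P$. Let $B'_s$ be the set of the points of $B'$ that follow $s'$ under $f_t$.

\begin{prop}\label{rescale}
Let $\ep$ be small in terms of $\ell$, and let $\ep''>0$. If $\rho$ is small, and then $N$ is large, the branches $B'_s$ satisfy (S1) in the box $B'$, with $\ep''$ and $h_{s,t}$, for all $|t|\le t_0$. The orbit of a point of $B'_s$ along $s'$ is clean, except at its $m$-th iterate, which lies over $G$.
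\end{prop}

\begin{dem}
Given $(x',\hat y,\hat z)\in\BB$, we look for an orbit along the route that starts with these $\hat y$ and $\hat z$, and ends at a point $(x',Y',Z')$. Write $Y_2=y_*+\sigma^{-N}w$, and take $Z_1,w,Y',X_2,Z_3$ as unknowns. The two linear passages give
$$X_1=A_s^{-N_s}X_2,\quad Z_2=\lambda_s^{N_s}Z_1,\quad Z'=\lambda^NZ_3,\quad X_3=A^{-N}X(x',Y',Z').$$
By (\ref{insert}), the remaining equations are
\begin{equation}\label{eqs}
\begin{aligned}
Z_1&=\psi(Y,Z,X_1),\\
w&=\nu^{-1}\tilde h(\psi_0^{-1}(Z_1))+\sigma^N\sigma_s^{N_s}\phi(Y,Z,X_1),\\
Y'&=\sigma^N\phi^*(y_*+\sigma^{-N}w,Z_2,X_3),\\
(X_2,Z_3)&=(\chi^*,\psi^*)(y_*+\sigma^{-N}w,Z_2,X_3).
\end{aligned}
\end{equation}

Regard $Z,X_1,Z_2,X_3$ as functions of the data and of the unknowns. By Remark \ref{saddles}, their $C^2$ norms are at most a constant, independent of $N$, times $\ep^{N/2}$. On the other hand $|\sigma^N\sigma_s^{N_s}|\le51^{(\ell+1)N}$. We require
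$$51^{\ell+1}\sqrt\ep<1 .$$
Then, by (\ref{vanish}), as $N\to\infty$ the right-hand sides of (\ref{eqs}) converge in $C^2$ to those of
$$Z_1=\psi_0(Y),\quad w=\nu^{-1}\tilde h(\psi_0^{-1}(Z_1)),\quad Y'=\nu w,\quad(X_2,Z_3)=(\chi^*,\psi^*)(y_*,0,0).$$
The limit system is triangular. By the implicit function theorem, (\ref{eqs}) has a solution for large $N$, which converges in $C^2$ to the solution of the limit system, uniformly in $t$.

In the limit $Y'=\tilde h(Y)$. Also $\hat z'=\ep^{-N/2}\lambda^NZ_3\to0$. Hence
$$(x,\hat y',\hat z')\longrightarrow\big(\chi(y_0+\rho\hat y,0,0),\ h_{s,t}(\hat y),\ 0\big)\qquad\mbox{in }C^2 .$$
The first component is $O(\rho)$-close in $C^2$ to an interior point of $\XX$. This is the estimate in (S1).

For small $\rho$ and large $N$, the orbit that we found stays close to the orbit of $q_s$, then to the connecting orbit, and finally to $\mathcal N\cap\{Z=0\}$. So it meets the supports only at the end of $T_s$, as we assumed. It follows $s'$, and it is clean except at its $m$-th iterate, which is close to $\gamma_s$.

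It remains to see that we found all of $B'_s$. The subset of $B'$ with given $\hat y$ and $\hat z$ is a strong disc of $\sys$. By Lemma \ref{discs}(i), its points that follow $s'$ are mapped diffeomorphically onto a graph over $\XX$. So there is exactly one of them for each $x'$.
\end{dem}

\section{Proof of Theorem \ref{replicate}.}\label{sec6}

Take $\ep(\ell)$ small enough for all the preceding statements. Take $t_0$ and $\ep''$ from Lemma \ref{getwild}. We make the following choices, according to the required form of the words.

For (A), take $R_a=P$, with a connecting orbit $a^\infty b^2a^\infty$, and $R_b=Q$, with a connecting orbit $b^\infty a^\infty$. For (B), take $R_a=R_b=P$, with connecting orbits $a^\infty$ for $s=a$ and $a^\infty b\,a^\infty$ for $s=b$. For (C), take $R_a=R_b=P$, with both connecting orbits of the form $a^\infty$.

Apply Propositions \ref{flat} and \ref{rescale}. The word $s'$ starts with $a^ms$, and the words have the required forms. As $N\to\infty$ we have $\tau'_a=2N\tau_a+O(1)$, and
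$$\tau'_b=N\tau_a+\ell N\tau_b+O(1)\ \mbox{ in case (A)},\qquad\tau'_b=2N\tau_a+O(1)\ \mbox{ in cases (B) and (C)}.$$
So $\tau'_b\ge\tau'_a/3$. In case (A), the proportion of $\tau'_a$ spent on letters $b$ tends to $0$. The proportion of $\tau'_b$ spent on letters $a$ tends to $\tau_a/(\tau_a+\ell\tau_b)<3/\ell$.

The sets $B'_a$ and $B'_b$ are disjoint, because the two words differ after $a^m$. We take $E'=E^+$ as the new trap, and check the remaining conditions.

\medskip

{\em Condition (S3).} Let $D\subset B'$ be a disc where $\hat y$ and $\hat z$ are constant. It is a strong disc of $\sys$, and it contains a point of $B'_a$ and a point of $B'_b$.

The orbits of these two points are clean during the common prefix $a^m$. Apply Lemma \ref{discs} to $D$ and to its successive images. It shows that every point of $D\setminus\bas(E')$ follows $a^m$, and then enters $B_a$ or $B_b$.

If it enters $B_s$, its image lies on the same strong disc as the image of the chosen point of $B'_s$. The rest of the orbit of the latter is clean. By Lemma \ref{discs} again, our point follows the whole word $s'$. So it belongs to $B'_s$.

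\medskip

{\em Condition (S2).} The levels of $\sys'$ are contained in those of $\sys$, so they avoid $E$. They meet $B$ only over $O_a\cup O_b\cup G$, so they avoid $E'$.

Let $p$ be an intermediate iterate by $F$ of a point of $B'_s$, and suppose that $p\in B'$. During the last $N$ steps, before the final point, $|Y|$ is too small for the orbit to be in $B'$. So more than $m$ steps remain after $p$.

Consider the disc $D$ through $p$ as above, and its successive images along $a^m$. Each of the first $m$ discs contains a point over $O_a$, so by (M5) the letter $b$ would send the orbit of $p$ to a point over $J$. This does not happen. Hence $p$ follows $a^m$, and $F^m(p)$ lies on a strong disc that has a point over $G$. Such a disc has no point over $O_a\cup O_b$. This is a second step that is not clean, which contradicts Proposition \ref{rescale}.

\medskip

{\em The mesh.} By the proof of Proposition \ref{rescale}, each branch of $\sys'$ has diameter $O(\rho)+o(1)$ as $N\to\infty$. Consider the points of $B'_s$ that return to a given branch. Their initial points, their final points, and each of the variables $X_i,Y_i,Z_i$, range over sets of diameter $O(\rho)+o(1)$.

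Along a linear passage, $X$ and $Y$ contract backwards and $Z$ contracts forwards. So the same bound holds at all the intermediate steps. The number of the other steps of $F$, and the number of iterates of $f$ in each step, do not depend on $\rho$ or $N$. Thus the mesh is less than $\delta$ if $\rho$ is small and $N$ is large.

\medskip

The level in the middle of the last passage tends to $P$ as $N\to\infty$, so it is contained in $V$. The orbit of $P$ does not meet $B'$, so no level contains $P$.

We have obtained a family of descendants that satisfies the hypothesis of Lemma \ref{getwild}. That lemma gives a last perturbation that makes the descendant a wild $\ep'$-system. It is arbitrarily small, so it preserves all the other properties, which are open. $\;\;\Box$

\section{Conclusion of the main result.}\label{sec7}

To start the induction we need one wild system.

\begin{lema}\label{start}
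For every $\ep'>0$, some $C^\infty$ diffeomorphism of $M$ has a wild $\ep'$-system with $\tau_a=\tau_b=1$.
\end{lema}

\begin{dem}
Let $\Delta=I\times[-1,1]$ and let $\mu>0$ be small. We embed $[-3,3]^{d-2}\times\Delta$ in its interior by the product of the following maps.
\begin{itemize}
\item In the variables $(x_1,z)$, a Smale horseshoe. It has two affine branches in $[-1,1]^2$, which expand $x_1$ by $1/\mu$. It sends all the other points to $\{|x_1|>1\}$.
\item In each variable $x_i$ with $i\ge2$, an increasing embedding of $[-3,3]$ in its interior, equal to $x_i/\mu$ on $[-2\mu,2\mu]$.
\item In the variable $y$, the map $y\mapsto\mu y$.
\end{itemize}
We place the domain in a chart. By the disc theorem (\cite{Pa}), the embedding extends to a diffeomorphism of $M$. The part $E$ of the domain where $x\notin\mathrm{int}\,\XX$ is a trap, and (S2) and (S3) hold with $B=\XX\times\Delta$. The two branches act on $\Delta$ by affine embeddings $e_a,e_b$ with disjoint images.

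Put $c_a=\mu$ and $c_b=-\mu$. The maps
$$e_{s,t}(y,z)=\big(h_{s,t}(y)+\mu z,\ c_s\pm\mu^2y\big)$$
also embed $\Delta$ in its interior with disjoint images. We choose the signs so that $e_{s,t}$ and $e_s$ have the same orientation.

By the disc theorem and isotopy extension, there are isotopies $\theta^t_u$, $0\le u\le1$, supported in $\mathrm{int}\,\Delta$ and continuous in $t$, with $\theta^t_0=\mathrm{id}$ and $\theta^t_1\circ e_s=e_{s,t}$. Compose our diffeomorphism with $(x,p)\mapsto(x,\theta^t_{u(x)}(p))$, where $u$ is a bump function equal to $1$ on $\XX$ and supported in $(-2,2)^{d-2}$. This preserves $E$, (S2) and (S3). For small $\mu$, the resulting family satisfies the hypothesis of Lemma \ref{getwild}.
\end{dem}

\noindent{\em End of the proof of Theorem \ref{main}:}
Put $\ell_n=2^{n+5}$ for $n\ge0$. Apply Lemma \ref{start} with $\ep'=\ep(\ell_0)$. Let $\mathcal U$ be a $C^2$ neighborhood of the resulting map on which its system $\sys_0$ persists as a wild $\ep(\ell_0)$-system.

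Fix $r$ and one of the types (A), (B), (C). It is enough to find a residual set for this type. We say that $\sys_0$ is of generation $0$. A system of generation $n+1$ is a descendant of one of generation $n$ that is a wild $\ep(\ell_{n+1})$-system, has mesh less than $1/(n+1)$, and has words of the chosen type with $\ell=\ell_n$.

Suppose that a system of generation $n$ persists on an open subset of $\Diff^r(M)$. This subset contains $C^\infty$ maps. By Theorem \ref{replicate}, with $k$ large, on a smaller open set the system has a descendant of generation $n+1$. Apply the theorem again, with a neighborhood $V$ of $P$ whose closure is disjoint from the levels of that descendant. On a still smaller open set there are two such descendants. Their sets $\Lambda$ are disjoint, because every orbit of the second meets $V$.

We define inductively families $\mathcal F_n$ of pairwise disjoint open sets, with dense union in $\mathcal U\cap\Diff^r(M)$. Each member of $\mathcal F_n$ carries $2^n$ systems of generation $n$. We start with $\mathcal F_0=\{\mathcal U\cap\Diff^r(M)\}$. Inside each member of $\mathcal F_n$ we take a maximal family of disjoint open sets on which each of its systems has two descendants as above. These sets form $\mathcal F_{n+1}$. Their union is dense by the previous paragraph.

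The maps that belong to a member of $\mathcal F_n$ for every $n$ form a residual set. Let $f$ be one of them. It has uncountably many infinite sequences $\sys_0,\sys_1,\dots$ of successive descendants, and the sets
$$C=\bigcap_n\Lambda_n$$
that they define are non-empty and pairwise disjoint. We fix one sequence and study $C$.

The sets $\Lambda_n$ decrease to $C$ and their meshes tend to $0$. By Lemma \ref{coding}, any two points of $C$ are joined by $\delta$-pseudo-orbits for every $\delta>0$. By the same lemma, the class that contains $C$ is contained in every $\Lambda_n$. So $C$ is a chain recurrence class. It is aperiodic, because both return times at least double from each generation to the next.

Moreover, the maps $\pi_n$ conjugate $f|_C$ to the inverse limit of the spaces $\Omega_n$. Indeed, a point of the inverse limit determines a decreasing sequence of non-empty compact fibers, whose diameters tend to $0$.

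Below, $a_n$ and $b_n$ are the letters of generation $n$. We regard them also as words in the letters of the earlier generations.

\medskip

{\em Type (A).} The word $a_{n+1}$ contains the four words of length two in $a_n,b_n$. Both $a_{n+2}$ and $b_{n+2}$ contain $a_{n+1}$. So every forward orbit in $C$ visits every cell of generation $n$ infinitely often. Hence $C$ is minimal.

Consider a bi-infinite concatenation of the words $a_{n+1}$ and $b_{n+1}$. A maximal block of letters $b_n$ of length two marks an occurrence of $a_{n+1}$, at a known position. One of length one marks an occurrence of $b_{n+1}$ in the same way. So each map $\Omega_{n+1}\to\Omega_n$ is injective. Therefore $\pi_0$ conjugates $f|_C$ to a subshift of $\Omega_0=\{a,b\}^{\mathbb Z}$.

We have $\sum_n4/\ell_n=1/4$. So the frequency of $a_0$ is at least $3/4$ in $a_n$ and at most $1/4$ in $b_n$, for every $n$. Both words occur in $C$, and their lengths tend to infinity. Hence $C$ is not uniquely ergodic.

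\medskip

{\em Type (B).} The points that follow $a_n^\infty$ for every $n$ form an adding machine $C_0\subset C$. Consider the point $p\in C$ whose time zero lies, for every $n$, in the first of the two letters $b_n$ of an occurrence of $b_{n+1}$. It does not belong to $C_0$, so $C$ is not minimal.

The word $b_nb_n$ does not occur in $C$, and the other three words of length two occur in $b_{n+1}$. So an orbit that follows $b_{n+1}$ visits all the cells of generation $n$ that meet $C$. The future of $p$ contains a complete copy of $b_{n+1}$, namely the second one in $b_{n+2}$, at a time that tends to infinity with $n$. Hence the $\omega$-limit set of $p$ is $C$.

\medskip

{\em Type (C).} Define $C_0$ as in the previous case. The word $a_n$ contains no letter $b_0$. The word $b_n$ contains exactly one, at a distance from both ends that tends to infinity with $n$. So the itinerary of generation $0$ of a point of $C$ contains at most one letter $b_0$.

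If it contains none, the point is in $C_0$. If it contains one, the position of that letter determines the itineraries of all the generations, and every position occurs. So $C\setminus C_0$ is a single orbit, asymptotic to $C_0$ in both time directions. All the $\omega$-limit sets and all the invariant probability measures of $f|_C$ are carried by $C_0$. Thus $C$ is uniquely ergodic and not transitive. $\;\;\Box$

\begin{thebibliography}{BCDG 2013}

\bibitem[BCDG 2013]{BCDG} C. Bonatti, S. Crovisier, L. J. D\'{\i}az and N. Gourmelon. {\em Internal perturbations of homoclinic classes: non-domination, cycles, and self-replication.} Ergodic Theory Dynam. Systems {\bf 33} (2013), pp 739--776.

\bibitem[BD 2003]{BD} C. Bonatti and L. J. D\'{\i}az. {\em On maximal transitive sets of generic diffeomorphisms.} Publ. Math. IH\'ES {\bf 96} (2003), pp 171--197.

\bibitem[BDV 2005]{BDV} C. Bonatti, L. J. D\'{\i}az and M. Viana. {\em Dynamics beyond uniform hyperbolicity.} Encyclopaedia of Mathematical Sciences 102, Springer (2005).

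\bibitem[BS 2015]{BS1} C. Bonatti and K. Shinohara. {\em Flexible periodic points.} Ergodic Theory Dynam. Systems {\bf 35} (2015), pp 1394--1422.

\bibitem[BS 2024]{BS2} C. Bonatti and K. Shinohara. {\em Aperiodic chain recurrence classes of $C^1$-generic diffeomorphisms.} Invent. Math. {\bf 238} (2024).

\bibitem[C 2014]{C} S. Crovisier. {\em Dynamics of $C^1$-diffeomorphisms: global description and prospects for classification.} Proc. Int. Congr. Math., Seoul, Vol. III (2014), pp 571--595.

\bibitem[GTS 2007]{GTS} S. Gonchenko, D. Turaev and L. Shilnikov. {\em Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps.} Nonlinearity {\bf 20} (2007), pp 241--275.

\bibitem[HPS 1977]{HPS} M. Hirsch, C. Pugh and M. Shub. {\em Invariant manifolds.} Lecture Notes in Mathematics 583, Springer (1977).

\bibitem[K 2000]{K} V. Kaloshin. {\em Generic diffeomorphisms with superexponential growth of number of periodic orbits.} Comm. Math. Phys. {\bf 211} (2000), pp 253--271.

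\bibitem[MT 2026]{MT} D. Mints and D. Turaev. {\em High order tangencies, paratangencies, and universal dynamics.} arXiv:2611.29561 (2026).

\bibitem[N 1979]{N} S. Newhouse. {\em The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms.} Publ. Math. IH\'ES {\bf 50} (1979), pp 101--151.

\bibitem[P 1960]{Pa} R. Palais. {\em Extending diffeomorphisms.} Proc. Amer. Math. Soc. {\bf 11} (1960), pp 274--277.

\bibitem[PT 1993]{PT} J. Palis and F. Takens. {\em Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations.} Cambridge University Press (1993).

\bibitem[S 1958]{S} S. Sternberg. {\em On the structure of local homeomorphisms of Euclidean $n$-space, II.} Amer. J. Math. {\bf 80} (1958), pp 623--631.

\end{thebibliography}
\end{document}
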